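\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{assumption}[theorem]{Assumption}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\T}{\mathbb T}
\newcommand{\e}{\varepsilon}
\newcommand{\Le}{|\log\varepsilon|}
\newcommand{\cL}{\mathcal L}
\newcommand{\cH}{\mathcal H}
\newcommand{\cT}{\mathcal T}
\newcommand{\fB}{\mathfrak B}
\newcommand{\fm}{\mathfrak m}
\newcommand{\n}{\mathbf n}
\newcommand{\mres}{\mathbin{\llcorner}}
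\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sym}{sym}

\title[Refraction of vortex filaments at a moving interface]
{Refraction of vortex filaments at a moving interface in the
Keller--Rubinstein--Sternberg problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{35K57, 35B25, 35Q56, 53E10}
\keywords{vector-valued Allen--Cahn equation; minimal pairs; vortex filament;
Snell's law; relative energy}

\begin{document}

\begin{abstract}
Let $F$ be a potential that vanishes on two closed manifolds $N^\pm$. We study
the Allen--Cahn system for $F$ on $\T^3$ with initial data that contain vortex
filaments as well as a phase interface. When the minimal pairs of $F$ tie a
nontrivial loop in $N^+$ to one in $N^-$, a filament that reaches the interface
must cross it. We prove that, as long as the limiting flow is smooth, the
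interface moves by mean curvature, the filament moves by curvature in each
phase, and the crossing angles obey Snell's law
\[
   \lambda^+\sin\alpha^+=\lambda^-\sin\alpha^-,
\]
where $\lambda^\pm$ are the line tensions of the two wells. No symmetry of $F$
and no uniqueness or nondegeneracy of its minimal connections is assumed. The
theorem covers all oblique crossings below a threshold, the line tension of a
vortex bound to the interface, which we show is always positive. For
homothetic wells, including the concentric circles of Bronsard and Stoth
(\emph{Trans. Amer. Math. Soc.} 350 (1998), 4931--4953), the threshold imposes
no restriction.
\end{abstract}

\maketitle

\section{Introduction}

Rubinstein, Sternberg, and Keller \cite{RSK1,RSK2} asked how solutions of
\begin{equation}\label{eq:AC}
   \partial_tu^\e=\Delta u^\e-\e^{-2}\nabla F(u^\e)
\end{equation}
behave as $\e\to0$ when $F\ge0$ vanishes on two disjoint closed manifolds
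$N^\pm\subset\R^L$. In the expected limit, a hypersurface $\Gamma_t$ moving by
mean curvature separates two harmonic map heat flows into $N^\pm$. Their traces
on $\Gamma_t$ lie in the set $\Lambda_F$ of minimal pairs \cite{LPW} and
satisfy a conormal condition. Smooth solutions of this system were constructed
for short times by Lin--Wang \cite{LW} when $\Lambda_F$ is a graph, and by
X.~Wang \cite{Wshort} for an arbitrary trace manifold. Convergence was proved
for concentric spherical wells by Bronsard--Stoth \cite{BS} and Dong--Wang
\cite{DW}, for the isotropic--nematic transition by Laux--Liu \cite{LL}, and
for the matrix-valued equation by Fei--Lin--Wang--Zhang \cite{FLWZ} and
X.~Wang \cite{Wmatrix}. Liu \cite{Liu} obtained the heat flows and the minimal
pair condition for potentials that depend only on the distance to the wells.

These convergence theorems concern phase fields of finite Dirichlet energy.
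This excludes vortices, although the wells in the basic examples are not simply
connected. In three dimensions a vortex is a filament with energy of order
$\Le$, between the order $\e^{-1}$ of the interface and the order $1$ of the
harmonic maps. For the single well $\mathbb S^1$, filaments move by curvature.
This is due to Lin \cite{Lin} and Jerrard--Soner \cite{JS} for smooth flows,
and to Ambrosio--Soner \cite{AS} and Bethuel--Orlandi--Smets \cite{BOS} in the
sense of Brakke. Static vortices in a medium with a fixed discontinuity were
studied by Lassoued--Mironescu \cite{LM}.

The present paper determines what happens when a filament passes through the
moving interface. The minimal pair condition transmits the topological charge
from one phase to the other, but the energy per unit length changes from
$\lambda^+\Le$ to $\lambda^-\Le$. The filament therefore bends. If $\tau^\pm$
are its one-sided unit tangents and $P_\Gamma$ is the projection onto the
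tangent plane of $\Gamma_t$, the law is
\begin{equation}\label{eq:snell}
   \lambda^+P_\Gamma\tau^+=\lambda^-P_\Gamma\tau^- .
\end{equation}
It is the natural boundary condition for the weighted length of the filament,
as the conormal condition is for the Dirichlet energy of the phase fields. We
are not aware of an earlier derivation of \eqref{eq:snell} from \eqref{eq:AC}
for any potential.

Two difficulties arise. First, confining the energy near a curve, as in
\cite{JS,Lin}, cannot give \eqref{eq:snell}. That argument works for any
energy density, whereas \eqref{eq:snell} depends on the exact densities and on
the fact that the two halves of the filament cannot separate. Second, the
halves are joined inside the transition layer. For a general potential the
profiles in this layer need not be unique or isolated, and there is no Jacobian
with which to follow a vortex through it.

\subsection*{Summary of results}
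Under a purely topological assumption on $\Lambda_F$, the energy of $u^\e$ in
excess of the interfacial energy, divided by $\Le$, converges at every time to
the weighted length measure of a filament that moves by curvature and satisfies
\eqref{eq:snell} (Theorem~\ref{thm:main}). The crossings must be oblique, and
the common length of the vectors in \eqref{eq:snell} must stay below a constant
$\lambda^\Gamma$ defined by a planar cell problem. This constant is always
positive (Proposition~\ref{prop:positive}). For homothetic wells every oblique
crossing is covered (Corollary~\ref{cor:homothetic}). Initial data are
constructed in Proposition~\ref{prop:data}.

\subsection*{Ideas of the proof}
We show that a weighted energy can neither fall below a topological bound nor
rise above it. There are three parts.
\begin{enumerate}[label=\emph{(\arabic*)},leftmargin=2.3em]
\item \emph{A weighted relative energy.} We remove the interfacial energy by
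the method of Fischer--Laux--Simon \cite{FLS}, in the vectorial form of
\cite{LL,Liu}, and insert a weight $\varphi$. A correction of the transport
field in a slab of width $\Le^{-1}$ reduces the effect of the layer to the
relative energy in that slab.
\item \emph{A calibration of the broken filament.} We construct a circle-valued
function $s$ near the filament, with $|\nabla s|\le\lambda^\pm\varphi$ and
equality on the filament. Snell's law is what makes $s$ continuous across
$\Gamma_t$. The construction is in the spirit of the gradient-flow calibrations
of \cite{FHLS}.
\item \emph{Slicing through the layer.} Almost every level set of $s$ contains
a vortex. Playing a weighted energy inequality against a lower bound on slices
is an idea of Jerrard \cite{J11}. For a vortex in a bulk phase we use the ball
construction \cite{San,J99}, known for general wells from \cite{MRVS,CO}. For a
vortex in the layer we use a different argument, which counts high-energy lines
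at every scale. The stress tensor is identified as in \cite{AS}.
\end{enumerate}

\subsection*{Organization}
The results are stated in Section~\ref{sec:results}. Section~\ref{sec:lower}
contains the one- and two-dimensional estimates.
Sections~\ref{sec:relative}--\ref{sec:slicing} carry out the three parts above,
and Section~\ref{sec:proof} completes the proofs.

\section{Main results and applications}\label{sec:results}

\subsection{Minimal pairs and line tensions}
Let $F\in C^\infty(\R^L;[0,\infty))$ vanish exactly on $N^+\cup N^-$, where
$N^\pm$ are disjoint, closed, connected, smooth submanifolds. We assume that
$F\ge c\dist^2(\cdot,N^\pm)$ on the $\delta_N$-neighborhood of $N^\pm$. We take
$\delta_N$ so small that these neighborhoods are disjoint and tubular. We also
assume that $u\cdot\nabla F(u)\ge0$ outside a closed ball $\fB$ centered at $0$
that contains the wells. By the maximum principle $\fB$ is invariant under
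\eqref{eq:AC}. Set
\[
   e_\e(u):=\tfrac12|\nabla u|^2+\e^{-2}F(u).
\]

Let $c_F$ be the distance between $N^-$ and $N^+$ in the metric
$\sqrt{2F}\,|du|$. Fix a locally Lipschitz function $\Psi:\R^L\to[0,c_F]$ with
\begin{equation}\label{eq:Psi}
   \Psi=0\text{ on }N^-,\qquad \Psi=c_F\text{ on }N^+,\qquad
   |\nabla\Psi|\le\sqrt{2F}.
\end{equation}
The distance to $N^-$ in this metric, truncated at $c_F$, is one choice. Every
curve $\gamma:\R\to\R^L$ with $\gamma(\pm\infty)\in N^\pm$ satisfies
$\int(\frac12|\gamma'|^2+F(\gamma))\ge c_F$. If equality holds, $\gamma$ is a
\emph{minimal connection}. Such curves stay in $\fB$, since radial projection
would otherwise lower their energy. Their endpoints
$(\gamma(+\infty),\gamma(-\infty))$ form the set $\Lambda_F$.

\begin{assumption}\label{ass:top}
There are a closed submanifold $N_0\subset\R^K$ and continuous maps
$\Theta^\pm:N^\pm\to N_0$ such that $\Theta^+(p^+)=\Theta^-(p^-)$ for all
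$(p^+,p^-)\in\Lambda_F$. Each of $\Theta^\pm$ sends some loop to a
noncontractible loop.
\end{assumption}

For instance, if $\Lambda_F$ lies in the graph of a homotopy equivalence
$\Phi:N^+\to N^-$ and $\pi_1(N^-)\ne0$, take $\Theta^+=\Phi$ and
$\Theta^-=\mathrm{Id}$. By Lemma~\ref{lem:extension}, $\Theta^\pm$ extend to a
continuous map $\Theta:\R^L\to\R^K$ that is constant on each minimal
connection. We fix such a map and a tubular neighborhood of $N_0$. A loop $v$
is \emph{essential} if $\Theta\circ v$ lies in this neighborhood and is not
contractible there. The \emph{line tensions} of the wells are
\[
   \lambda^\pm:=\frac1{4\pi}\inf\bigl\{\operatorname{length}(v)^2:
   v\text{ is an essential loop in }N^\pm\bigr\}\in(0,\infty).
\]

A third tension is attached to the interface. Let $\mathcal A_\e$ consist of
the Lipschitz maps $v:Q=[0,l_1]\times[0,l_2]\to\fB$, with
$\Le^{-1}\le l_1,l_2\le1$, that satisfy the following conditions.
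\begin{enumerate}[label=(\roman*),leftmargin=2.3em]
\item The top side is mapped into the $\delta_N$-neighborhood of $N^+$, and the
bottom side into that of $N^-$. On both sides,
$\int(\frac12|\partial_1v|^2+\e^{-2}F(v))\le\Le^4$.
\item On both vertical sides,
$\int(\frac12|\partial_2v|^2+\e^{-2}F(v))\le c_F\e^{-1}+\Le^4$.
\item The loop $v|_{\partial Q}$ is essential.
\end{enumerate}
Define
\[
   \lambda^\Gamma:=\liminf_{\e\to0}\ \inf_{v\in\mathcal A_\e}\frac1{\Le}
   \Bigl(\int_Qe_\e(v)-\frac{c_Fl_1}\e\Bigr).
\]

\begin{proposition}[Positivity of the interfacial line tension]
\label{prop:positive}
Under Assumption~\ref{ass:top}, $\lambda^\Gamma>0$.
\end{proposition}

\subsection{The limiting flow and main theorem}
Let $(\Gamma_t)_{0\le t\le T}$ be a smooth mean curvature flow of closed
surfaces that separate $\T^3$ into open sets $\Omega_t^\pm$. Let $\rho(x,t)$ be
the signed distance to $\Gamma_t$, positive in $\Omega_t^+$. Thus
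$\partial_t\rho=\Delta\rho$ on $\Gamma_t$. Choose a smooth cutoff
$\theta:\R\to[0,1]$ with $\theta(r)=1-r^2$ near $0$ and $\theta<1$ away from
$0$. Its support is taken so small that $\xi:=\theta(\rho)\nabla\rho$ is
smooth. The \emph{relative energy density} is
\[
   R_\e:=e_\e(u^\e)-\e^{-1}\xi\cdot\nabla\Psi(u^\e)\ge0 .
\]

\begin{definition}[Refracted curvature flow]\label{def:flow}
A \emph{refracted curvature flow} is a family $(\cL_t)_{0\le t\le T}$ of finite
disjoint unions of embedded, oriented, closed curves with the following
properties.
\begin{enumerate}[label=(\roman*),leftmargin=2.3em]
\item $\cL_t$ meets $\Gamma_t$ in finitely many smoothly moving points $J(t)$,
called \emph{junctions}. At each junction it passes from one phase to the
other, and both one-sided unit tangents $\tau^\pm$ are transversal to
$\Gamma_t$.
\item The components of $\cL_t\setminus\Gamma_t$ are smooth in space and time
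up to their endpoints. Their normal velocity is their curvature vector $H$.
\item Snell's law \eqref{eq:snell} holds at each junction.
\end{enumerate}
We write $\alpha^\pm\in[0,\pi/2)$ for the angles between $\tau^\pm$ and the
normal line of $\Gamma_t$, and set
\[
   \fm_t:=\lambda^+\cH^1\mres(\cL_t\cap\Omega_t^+)
         +\lambda^-\cH^1\mres(\cL_t\cap\Omega_t^-).
\]
\end{definition}

Smooth maps $u_0^\e:\T^3\to\fB$ are \emph{well prepared} for
$(\Gamma_0,\cL_0)$ if the following hold as $\e\to0$.
\begin{enumerate}[label=(H\arabic*),leftmargin=3em]
\item $\dist(u_0^\e,N^\pm)\to0$ in measure on $\Omega_0^\pm$.
\item $\Le^{-1}R_\e(\cdot,0)\rightharpoonup\fm_0$ as measures.
\item Each component of $\cL_0$ meets a ball $U$ disjoint from $\Gamma_0$ such
that the convergence in (H1) is locally uniform on $U\setminus\cL_0$, and a
fixed small circle around that component in $U$ is mapped to an essential loop.
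\end{enumerate}

\begin{theorem}[Convergence to the refracted curvature flow]\label{thm:main}
Let $F$ satisfy Assumption~\ref{ass:top}. Let $(\cL_t)_{0\le t\le T}$ be a
refracted curvature flow such that, at all junctions and all times,
\begin{equation}\label{eq:angle}
   0<\lambda^+\sin\alpha^+=\lambda^-\sin\alpha^-<\lambda^\Gamma .
\end{equation}
Let $u^\e$ solve \eqref{eq:AC} with well-prepared initial data. Then for every
$t\in[0,T]$ we have $\dist(u^\e(\cdot,t),N^\pm)\to0$ in measure on
$\Omega_t^\pm$, and
\[
   \e\,e_\e(u^\e(\cdot,t))\rightharpoonup c_F\cH^2\mres\Gamma_t,
   \qquad
   \frac{R_\e(\cdot,t)}{\Le}\rightharpoonup\fm_t
\]
as measures on $\T^3$. Moreover,
$\Le^{-1}e_\e(u^\e(\cdot,t))\rightharpoonup\fm_t$ on $\T^3\setminus\Gamma_t$.
\end{theorem}

\begin{remark}[On the angle condition]
The upper bound in \eqref{eq:angle} says that the pull of the filament along
$\Gamma_t$ is smaller than the tension of a vortex lying in $\Gamma_t$. If the
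reverse inequality held, opening the junction into a short segment on
$\Gamma_t$ would formally lower the energy, so we expect the bound to be sharp.
The lower bound is a limitation of our method. It excludes normal incidence,
where the vector $P_\Gamma\tau^\pm\in\R^2$ vanishes, which is a condition of
codimension two.
\end{remark}

\begin{remark}[Scope]
The theorem holds as long as $\Gamma_t$ and $\cL_t$ are smooth, and it takes
these flows as given. It does not identify the phase fields away from the
filament. Indeed, (H2) allows them to have unbounded Dirichlet energy of order
$o(\Le)$.
\end{remark}

\subsection{Initial data and homothetic wells}

\begin{proposition}[Well-prepared data]\label{prop:data}
Let $\gamma(\vartheta,\cdot)$, $\vartheta\in\mathbb S^1$, be a smooth family of
minimal connections. Suppose that its ends $\gamma(\cdot,\pm\infty)$ are
shortest essential loops in $N^\pm$, with constant speed, and that $\gamma$ and
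its first derivatives converge exponentially at both ends. If $\cL_0$ is
null-homologous, then well-prepared data for $(\Gamma_0,\cL_0)$ exist.
\end{proposition}

We say that $F$ has \emph{homothetic wells} if $N^\pm=a^\pm N_0$, where
$0<a^-<a^+$ and $N_0\subset\mathbb S^{L-1}$ is not simply connected, and if
\begin{equation}\label{eq:homothetic}
   F(u)\ge f_0(|u|)+c\dist^2(u,\mathcal K)\ \text{ on }\fB,
   \qquad F(u)=f_0(|u|)\ \text{ on }\mathcal K .
\end{equation}
Here $\mathcal K:=\{r\omega:a^-\le r\le a^+,\ \omega\in N_0\}$, and $f_0\ge0$
is continuous and positive exactly on $(a^-,a^+)$. We then take
$\Psi(u)=\int_0^{|u|}\sqrt{2f_0}$. The minimal connections are the radial
segments of $\mathcal K$, and we take $\Theta(u)=u/\max\{|u|,a^-\}$. The
potential $\frac14(|u|^2-a^2)^2(|u|^2-b^2)^2$ on $\R^2$, with the concentric
circular wells of \cite{BS,DW}, is an example. One may also take for $N_0$ a
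copy of $\mathbb{RP}^2$ or $\mathrm{SO}(3)$.

\begin{corollary}[Homothetic wells]\label{cor:homothetic}
If $F$ has homothetic wells, then $\lambda^\Gamma\ge\lambda^-$. Hence
Theorem~\ref{thm:main} applies to every refracted curvature flow with
$\alpha^\pm\ne0$, and Snell's law reads
\[
   (a^+)^2\sin\alpha^+=(a^-)^2\sin\alpha^-.
\]
Well-prepared data exist whenever $\cL_0$ is null-homologous.
\end{corollary}

\subsection*{Notation guide}
\begin{itemize}[leftmargin=2.3em,itemsep=0pt]
\item $\rho$: signed distance to $\Gamma_t$; $d$: distance to $\cL_t$;
$\ell:=\Le^{-1}$.
\item $\lambda$: the function equal to $\lambda^\pm$ on $\Omega_t^\pm$.
\item $\lambda_*$: a fixed number with
$\max_{t,J}\lambda^\pm\sin\alpha^\pm<\lambda_*<\lambda^\Gamma$.
\item \emph{Piecewise smooth}: continuous, and smooth in $(x,t)$ on the closure
of each phase.
\item $c,C$: positive constants independent of $\e$ and $t$. Further
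dependence is shown by subscripts.
\end{itemize}

\section{Lower bounds in one and two dimensions}\label{sec:lower}

\subsection{Nearly minimal connections}
Let $\gamma:[y_-,y_+]\to\fB$ satisfy $\Psi(\gamma(0))=c_F/2$ and
\[
   \int\bigl(\tfrac12|\gamma'|^2+F(\gamma)-(\Psi\circ\gamma)'\bigr)\le\beta,
\]
with $\beta$ small. The integrand is nonnegative by \eqref{eq:Psi}. Hence
$\Psi(\gamma(y))\ge c_F/4$ for $y\ge0$. On $\fB\cap\{\Psi\ge c_F/4\}$ we have
$c_F-\Psi\le CF$. The tail energy
$G(y):=\int_y^{y_+}(\frac12|\gamma'|^2+F(\gamma))$ therefore satisfies
\[
   G\le c_F-\Psi(\gamma)+\beta\le-CG'+\beta ,
\]
and so
\begin{equation}\label{eq:tail}
   G(y)\le\beta+Ce^{-y/C}\qquad(y\ge0).
\end{equation}
Apply the Cauchy--Schwarz inequality on each unit interval up to
$y=C|\log\beta|$, and once on the remaining interval. This gives
\begin{equation}\label{eq:drift}
   |\gamma(y)-\gamma(y')|\le C\bigl(e^{-y/C}+\sqrt\beta\,|\log\beta|
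   +\sqrt{\beta(y'-y)}\bigr)\qquad(0\le y\le y').
\end{equation}
Symmetric estimates hold for $y\le0$. For minimal connections they hold with
$\beta=0$.

\begin{lemma}[Extension of $\Theta^\pm$]\label{lem:extension}
The maps $\Theta^\pm$ have a common continuous extension
$\Theta:\R^L\to\R^K$ that is constant on every minimal connection.
\end{lemma}

\begin{proof}
Assign to each minimal connection the common value of $\Theta^\pm$ at its ends.
If two minimal connections meet, exchanging their halves gives two connections
of total energy $2c_F$. Both are then minimal, so the two values agree. A
minimal connection that reaches a well stays at that point, so the assignment
is consistent with $\Theta^\pm$.

By \eqref{eq:drift} and the Arzel\`a--Ascoli theorem, the minimal connections
with $\Psi(\gamma(0))=c_F/2$ form a compact subset of $C([-\infty,\infty])$.
Hence the union of the wells and the minimal connections is compact, and
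$\Theta$ is continuous on it. Apply Tietze's theorem.
\end{proof}

For a curve $v$ set
$\mathcal E(v):=\int(\frac12|v'|^2+\e^{-2}F(v)-\e^{-1}(\Psi\circ v)')$.

\begin{lemma}[Small oscillation across the layer]\label{lem:osc}
For every $\eta>0$ there is $\kappa>0$ with the following property. Let
$r\ge\e$, and let $v:[0,l]\to\fB$ satisfy
\[
   \dist(v(0),N^-)\le\kappa,\qquad\dist(v(l),N^+)\le\kappa,\qquad
   \mathcal E(v)\le\kappa/r .
\]
Then $\dist(\Theta(v),N_0)\le\eta$ on $[0,l]$, and $\Theta(v)$ has oscillation
at most $\eta$ on every interval of length $r$.
\end{lemma}

\begin{proof}
Suppose the claim fails along a sequence with $\kappa\to0$. Choose $x_0$ with
$\Psi(v(x_0))=c_F/2$ and put $\gamma_\kappa(y):=v(x_0+\e y)$. Then
\eqref{eq:tail} and \eqref{eq:drift} hold with $\beta=\kappa\e/r\le\kappa$.

Let $Y$ be large. By \eqref{eq:tail} and the endpoint condition,
$\gamma_\kappa$ is within $Ce^{-Y/C}+o(1)$ of $N^+$ on $\{y\ge Y\}$. By
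\eqref{eq:drift}, its oscillation there is at most $Ce^{-Y/C}+o(1)$ on
intervals of length $r/\e$. The same holds on $\{y\le-Y\}$ with $N^-$.

Extend $\gamma_\kappa$ by constants. A subsequence converges locally uniformly
to a curve of energy at most $c_F$, which has limits in $N^\pm$ by the
preceding bounds. This curve is a minimal connection. Thus
$\Theta(\gamma_\kappa)$ converges uniformly on $[-Y,Y]$ to a point of $N_0$.
For large $Y$ this is a contradiction, since $\Theta$ is uniformly continuous
on $\fB$.
\end{proof}

\subsection{A vortex in a bulk phase}
The next lemma is a form of the ball construction. We give the proof because
the potential may vanish away from the well under consideration.

\begin{lemma}\label{lem:ball}
Let $W\ge0$ be continuous, with $W\ge c\dist^2(\cdot,N^\pm)$ on the
$\delta_N$-neighborhood of $N^\pm$. Let $D\subset\R^2$ be compact and convex,
with inradius at least $\Le^{-2}$ and diameter at most $\Le$. Let
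$v:D\to\R^L$ be Lipschitz, and suppose that $v|_{\partial D}$ is an essential
loop in that neighborhood with
$\int_{\partial D}(\frac12|\partial_\tau v|^2+\e^{-2}W(v))\le\Le^5$. Then
\[
   \int_D\bigl(\tfrac12|\nabla v|^2+\e^{-2}W(v)\bigr)
   \ge(\lambda^\pm-o(1))\Le,
\]
where $o(1)$ does not depend on $D$ or $v$.
\end{lemma}

\begin{proof}
We may assume that the left side is at most $\lambda^\pm\Le$. Fix a small
$\delta>0$ and put $f:=\dist(v,N^\pm)$. The boundary bound gives $f<\delta/2$
on $\partial D$ for small $\e$. Extend $v$ outside $D$ so that it is constant
along rays from the incenter. If $j$ is a large constant and $r_1:=\Le^{-j}$,
this adds at most $1$ to the energy in the $2r_1$-neighborhood of $D$.

By the coarea formula,
\[
   \int_{\delta/2}^\delta\cH^1(\{f=a\})\,da
   \le C_\delta\int_D|\nabla v|\sqrt{W(v)}\le C_\delta\,\e\Le .
\]
So some level set $\{f=a\}$ is covered by finitely many disjoint closed discs
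that meet $D$ and have total radius $r_0\le C_\delta\e\Le$. The complement of
the discs is connected, and hence $f<\delta$ on it.

Now dilate all discs about their centers by a common factor. Whenever two discs
meet, replace them by a disc containing both whose radius is the sum of their
radii \cite{San}. Stop when the total radius is $r_1$. At each stage some
boundary circle is essential, because the outer boundary is. On an essential
circle of radius $r$, projection onto $N^\pm$ and the Cauchy--Schwarz
inequality give $\int\frac12|\partial_\tau v|^2\ge(1-C\delta)\lambda^\pm/r$.
Integrating over the dilation, we find that the energy is at least
$(1-C\delta)\lambda^\pm\log(r_1/r_0)-1$. Let $\e\to0$ and then $\delta\to0$.
\end{proof}

\subsection{A vortex in the layer}

\begin{proof}[Proof of Proposition~\ref{prop:positive}]
Let $v\in\mathcal A_\e$, and define
\[
   f(x_1):=\mathcal E(v(x_1,\cdot))\ge0,\qquad
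   g(x_2):=\tfrac12\int_0^{l_1}|\partial_1v(x_1,x_2)|^2\,dx_1 .
\]
By (i), $F(v)\le C\e\Le^4$ on the horizontal sides. There $\Psi(v)$ differs
from $c_F$, respectively $0$, by at most $CF(v)$. Consequently
\begin{equation}\label{eq:cell}
   \int f+\int g=\int_Q\bigl(e_\e(v)-\e^{-1}\partial_2\Psi(v)\bigr)
   =\int_Qe_\e(v)-\frac{c_Fl_1}\e+o(1),
\end{equation}
and $f,g\le C\Le^4$ on the four sides of $Q$.

Choose $\eta$ so small that a loop of diameter at most $4\eta$ that stays
within $3\eta$ of $N_0$ is contractible in the tubular neighborhood. Take
$\kappa$ from Lemma~\ref{lem:osc}. Decrease it so that
$|p-p'|\le\sqrt{2\kappa}$ implies $|\Theta(p)-\Theta(p')|\le\eta$ on $\fB$. We
claim that
\begin{equation}\label{eq:layercake}
   |\{f>\kappa/r\}|+|\{g>\kappa/r\}|\ge r/2
   \qquad\text{for }\e\le r\le\Le^{-5}.
\end{equation}
If not, there is a rectangular grid of mesh at most $r$, containing
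$\partial Q$, such that $f\le\kappa/r$ on its vertical lines and
$g\le\kappa/r$ on its horizontal lines. By Lemma~\ref{lem:osc}, $\Theta(v)$ is
within $\eta$ of $N_0$ on the vertical lines and oscillates by at most $\eta$
on each vertical edge. On a horizontal edge $v$ oscillates by at most
$\sqrt{2\kappa}$. So $\Theta(v)$ is contractible on the boundary of every cell,
and hence on $\partial Q$. This contradicts (iii).

The layer-cake formula and \eqref{eq:layercake} give
\[
   \int f+\int g\ge\int_{\kappa\Le^5}^{\kappa/\e}\frac\kappa{2a}\,da
   =\Bigl(\frac\kappa2-o(1)\Bigr)\Le .
\]
Thus $\lambda^\Gamma\ge\kappa/2$.
\end{proof}

\section{The weighted relative energy}\label{sec:relative}

We first smooth $\Psi$. Mollify $\min\{(\Psi-\e^3)_+,c_F-2\e^3\}$ at a
sufficiently small scale and multiply by $1-\e^3$. The result $\Psi_\e$ is
smooth and satisfies $|\nabla\Psi_\e|\le\sqrt{2F}$ and
$|\Psi_\e-\Psi|\le C\e^3$ on $\fB$. It takes values in an interval
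$[0,c_\e]\subset[0,c_F]$, and equals $0$ on $N^-$ and $c_\e$ on $N^+$.
Replacing $\Psi$ by $\Psi_\e$ changes $R_\e$ by $O(\e^2)$ as a distribution.
Since both versions are nonnegative, weak limits are unaffected. We make this
replacement from now on.

Write $u=u^\e$, $e=e_\e(u)$, $R=R_\e$, $\psi=\Psi_\e(u)$, and
\[
   p_i:=\partial_iu,\qquad q:=\e^{-1}\nabla\Psi_\e(u),\qquad
   p_i':=p_i-\xi_iq .
\]
We denote by $p\otimes p$ the $3\times3$ matrix $(p_i\cdot p_j)$, and by
$q\cdot p$ the vector $(q\cdot p_i)=\e^{-1}\nabla\psi$. For $b\in\R^3$ we put
$b\cdot p:=\sum_i b_ip_i$. Then
\begin{equation}\label{eq:coercive}
   R=\tfrac12|p'|^2+S,\qquad
   \tfrac12(1-\theta^2)|q|^2\le S\le\e^{-2}F(u),\qquad R\ge(1-\theta)e ,
\end{equation}
where $S:=\e^{-2}F(u)-\frac12\theta^2|q|^2$.

\subsection{The basic identity}
Let $\varphi>0$ and $V$ be a Lipschitz function and a Lipschitz vector field on
$\T^3\times[0,T]$. Set
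\begin{gather*}
   B:=\varphi V,\qquad b:=\nabla\varphi+B,\qquad
   g:=\partial_t\rho+V\cdot\nabla\rho,\qquad
   k:=\dv\xi-\theta\,\partial_t\rho,\\
   w:=\partial_tu-\frac{(\varphi\dv\xi-B\cdot\xi)\,q-b\cdot p'}{2\varphi},\qquad
   M:=\frac{b\otimes b}{4\varphi}+\frac{\partial_t\varphi+\dv B}2\,I
      -\sym\nabla B .
\end{gather*}
Since $\Gamma_t$ moves by mean curvature, $|k|\le C|\rho|$.

\begin{lemma}\label{lem:identity}
For almost every $t$,
\begin{equation}\label{eq:identity}
\begin{aligned}
   \frac d{dt}\int\varphi R+\int\varphi|w|^2
   =\int\Bigl(&M:(p'\otimes p')+(\partial_t\varphi+\dv B)S\\
   &+A|q|^2+Z\cdot(q\cdot p')\Bigr),
\end{aligned}
\end{equation}
where
\[
   A:=\tfrac14\varphi(k+\theta g)^2-\varphi\theta\theta'g,\qquad
   Z:=\tfrac12(k+\theta g)\,b-k\nabla\varphi-\nabla(\varphi\theta g).
\]
\end{lemma}

\begin{proof}
Equation \eqref{eq:AC} gives
\begin{equation}\label{eq:stress}
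   \partial_te=\dv(\partial_tu\cdot p)-|\partial_tu|^2,\qquad
   \dv(eI-p\otimes p)=-\partial_tu\cdot p .
\end{equation}
Test the first identity with $\varphi$ and the second with $B$. Add
\[
   -\frac d{dt}\int\varphi\,\xi\cdot(q\cdot p)
   =\int\dv(\varphi\xi)\,q\cdot\partial_tu
   -\partial_t(\varphi\xi)\cdot(q\cdot p).
\]
Add also the integral of $q\cdot p$ against the divergence-free field
$(\xi\cdot\nabla)B+B\dv\xi-(B\cdot\nabla)\xi-\xi\dv B$, which is zero.
Substituting $p_i=p_i'+\xi_iq$, we obtain
\begin{align*}
   \frac d{dt}\int\varphi R=\int{}&(\partial_t\varphi+\dv B)R
   -\varphi|\partial_tu|^2+\partial_tu\cdot(mq-b\cdot p')
   -\nabla B:(p'\otimes p')\\
   &-\bigl((\nabla B)^\top\xi\bigr)\cdot(q\cdot p')
   +X\cdot\bigl(q\cdot p'+\xi|q|^2\bigr),
\end{align*}
where $m:=\varphi\dv\xi-B\cdot\xi$ and
$X:=B\dv\xi-(B\cdot\nabla)\xi-\varphi\,\partial_t\xi$.

Complete the square in $\partial_tu$, and put
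$a:=\varphi\dv\xi+B\cdot\xi=\varphi(k+\theta g)$. The coefficient of $|q|^2$ is
\[
   \frac{m^2}{4\varphi}+X\cdot\xi
   =\frac{a^2}{4\varphi}-\frac12(\varphi\,\partial_t+B\cdot\nabla)|\xi|^2=A .
\]
Since $\xi$ is a gradient, we have
$(\nabla B)^\top\xi+(B\cdot\nabla)\xi=\nabla(B\cdot\xi)$ and
$\nabla\dv\xi-\partial_t\xi=\nabla k$. So the coefficient of $q\cdot p'$ is
\[
   -(\nabla B)^\top\xi+X-\frac m{2\varphi}\,b
   =-\nabla a+\varphi\nabla k+\frac a{2\varphi}\,b=Z .\qedhere
\]
\end{proof}

On an open set where $g=0$ we have $|A|\le C\rho^2$ and $|Z|\le C|\rho|$ on the
support of $\xi$, and both vanish outside it. By \eqref{eq:coercive}, the
integrand in \eqref{eq:identity} is then at most $CR$. In particular, choose a
smooth $V$ equal to $-\partial_t\rho\,\nabla\rho$ near the support of $\xi$.
Then, for every Lipschitz $\varphi>0$,
\begin{equation}\label{eq:crude}
   \frac d{dt}\int\varphi R+\int\varphi|w|^2\le C_\varphi\int R .
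\end{equation}
With $\varphi=1$, (H2) and Gronwall's inequality give
\begin{equation}\label{eq:apriori}
   \sup_{0\le t\le T}\int R\le C\Le .
\end{equation}

\subsection{Removing the calibration outside a thin slab}
Let $\chi$ be the indicator function of $\Omega_t^+$.

\begin{lemma}\label{lem:volume}
For small $\e$ and all $t$, we have
$\int_{\{|\rho|>\ell/16\}}|\psi-c_\e\chi|\le\e^{5/4}$. Consequently,
\begin{equation}\label{eq:negligible}
   \int f\cdot(q\cdot p)=o(1)
\end{equation}
uniformly over $t$ and over Lipschitz fields $f$ that vanish on
$\{|\rho|\le\ell/16\}$ and satisfy $|\dv f|\le C/\ell$.
\end{lemma}

\begin{proof}
Let $O_t$ be a component of $\{|\rho|>\ell/16\}$. By \eqref{eq:coercive} and
\eqref{eq:apriori}, $\int_{O_t}e\le C\Le^3$. Therefore
\[
   \int_{O_t}|\nabla\psi|\le C\e\Le^3,\qquad
   \int_{O_t}\min\{\psi,c_\e-\psi\}\le C\int_{O_t}F(u)\le C\e^2\Le^3 .
\]
The domains $O_t$ are uniformly smooth. If $\bar\psi(t)$ is the mean of $\psi$
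over $O_t$, the Sobolev--Poincar\'e inequality gives
$\|\psi-\bar\psi\|_{L^{3/2}(O_t)}\le C\e\Le^3$. Thus $\bar\psi(t)$ is within
$o(1)$ of $\{0,c_\e\}$. It is continuous in $t$, so by (H1) it is always near
$c_\e\chi$. The set where $|\psi-c_\e\chi|>c_\e/2$ then has measure at most
$C(\e\Le^3)^{3/2}$. This proves the first claim. The second follows by
integration by parts.
\end{proof}

Lemma~\ref{lem:volume} shows that $\psi\to c_F\chi$ in $L^1$, and its proof
shows that $\dist(u,N^\pm)\to0$ in measure on $\Omega_t^\pm$. Since
$\e e=\e R+\xi\cdot\nabla\psi$, we also obtain
$\e e\rightharpoonup c_F\cH^2\mres\Gamma_t$. These are the first two assertions
of Theorem~\ref{thm:main}.

Fix $\zeta\in C_c^\infty((-1,1);[0,1])$ with $\zeta=1$ on $[-\frac12,\frac12]$.
Define
\[
   \zeta_0:=\zeta(4\rho/\ell),\qquad
   \widetilde R:=\zeta_0R+(1-\zeta_0)e\ge0 .
\]
By \eqref{eq:negligible}, $\widetilde R-R\to0$ when tested with Lipschitz
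functions. So $\widetilde R/\Le$ and $R/\Le$ have the same weak limits, and on
$\T^3\setminus\Gamma_t$ these are also the weak limits of $e/\Le$.

\begin{proposition}[Weighted energy inequality]\label{prop:weighted}
Let $\varphi>0$ and $V$ be piecewise smooth, with $g=0$ on $\Gamma_t$. Then
\begin{equation}\label{eq:weighted}
\begin{aligned}
   \frac d{dt}\int\varphi R+\int\varphi|w_\ell|^2
   \le{}&C\int_{\{|\rho|\le\ell\}}\widetilde R\\
   &+\int_{\{|\rho|>\ell\}}\bigl(M:(p\otimes p)+C\e^{-2}F(u)\bigr)+o(1),
\end{aligned}
\end{equation}
uniformly in $t$. Here $w_\ell$ satisfies
$|\partial_tu|^2\le2|w_\ell|^2+Ce$.
\end{proposition}

\begin{proof}
Apply Lemma~\ref{lem:identity} with
$V_\ell:=V-\zeta(\rho/\ell)\,g\nabla\rho$. We mark the corresponding quantities
by a subscript $\ell$. Since $|g|\le C|\rho|$, the fields $V_\ell$ are
uniformly Lipschitz. Hence the coefficients in \eqref{eq:identity} are bounded,
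and their gradients away from $\Gamma_t$ are $O(1/\ell)$. Moreover, $g_\ell=0$
for $|\rho|\le\ell/2$, and $V_\ell=V$ for $|\rho|\ge\ell$.

Split the integrand using $\zeta_0$. The part with the factor $\zeta_0$ is at
most $C\zeta_0R$, because $g_\ell=0$ there. In the other part substitute
$p_i'=p_i-\xi_iq$, and use $S+|q|^2\le C\e^{-2}F(u)$. This part is at most
\[
   (1-\zeta_0)\bigl(M_\ell:(p\otimes p)+C\e^{-2}F(u)
   +(Z_\ell-2M_\ell\xi)\cdot(q\cdot p)\bigr).
\]
The last term integrates to $o(1)$ by \eqref{eq:negligible}. On
$\{|\rho|\le\ell\}$ the other two are at most $C(1-\zeta_0)e$.
\end{proof}

\section{A calibration of the refracted filament}\label{sec:calibration}

To simplify the notation, we assume from now on that $\cL_t$ is a single closed
curve. In general the constructions are made in disjoint tubes around the
components, and the resulting inequalities are added.

\begin{proposition}[Calibration]\label{prop:calibration}
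There are a number $\mathcal I>0$, closed tubes
$\cT=\cT_t=\{d\le\delta_0\}$, and piecewise smooth maps
\[
   s:\cT\to\R/\mathcal I\mathbb Z,\qquad
   \varphi:\T^3\to(0,\infty),\qquad V:\T^3\to\R^3,
\]
depending on $t$, with the following properties.
\begin{enumerate}[label=\emph{(\roman*)},leftmargin=2.3em]
\item On $\cL_t$ we have $\nabla s=\lambda\varphi\tau$, and
$\int\varphi\,d\fm_t=\mathcal I$. At each junction, $\varphi=1$.
\item On $\cT$ we have $c\le|\nabla s|/\lambda\le\varphi-cd^2$.
\item $\partial_t\rho+V\cdot\nabla\rho=0$ on $\Gamma_t$.
\item Let $\n:=\nabla s/|\nabla s|$. On $\cT\setminus\Gamma_t$, every unit
vector $\omega$ satisfies
\[
   M:(I-\omega\otimes\omega)\le C\bigl(d^2+1-(\omega\cdot\n)^2\bigr).
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Near a junction $J$, each closed phase has smooth coordinates in which it is a
half-space and the filament is the perpendicular half-axis. We extend functions
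from $\Gamma_t$ to that phase by making them constant in the direction of the
axis, and then cut off. If a function vanishes to second order at $J$, its
extension is $O(d^2)$. Extending $|x-J|^2$ to both sides and patching, we
obtain a piecewise smooth function $\eta$ comparable to $d^2$.

\emph{Step 1: the function $s$.} On each arc choose a smooth function $m>0$
such that
\begin{equation}\label{eq:jets}
   m=1,\qquad\partial_\tau m=\dot J\cdot\tau\qquad\text{at both endpoints},
\end{equation}
and such that $\int m\,d\cH^1$ does not depend on $t$. The latter is achieved
by adding a time-dependent multiple of a bump function in the interior of the
arc. Put $\mathcal I:=\int m\,d\fm_t$. Define $s$ on $\cL_t$ by
$\partial_\tau s=\lambda m$, with values at the junctions that are constant in
time. Let $v$ be the velocity of the point of $\cL_t$ at which $s$ has a given
value. Its normal part is $H$, and $v=\dot J$ at each junction.

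Extend $s$ from each arc to a smooth function $s^\pm$ with
$\nabla s^\pm=\lambda^\pm m\tau$ on the arc. By \eqref{eq:snell} and
\eqref{eq:jets}, $s^+-s^-=O(|x-J|^2)$ on $\Gamma_t$. Subtract the extension of
this difference from $s^+$. This makes $s$ continuous without changing its
gradient on $\cL_t$.

\emph{Step 2: the weight.} Let $\varphi_0:=|\nabla s|/\lambda$ on each side.
On $\cL_t$ we have $\varphi_0=m$. For $a\perp\tau$,
\[
   \lambda\,\partial_a\varphi_0=\nabla^2s(a,\tau)
   =\partial_\tau(\lambda m\tau)\cdot a=\lambda m\,H\cdot a .
\]
Hence $\nabla\varphi_0=mH+(\partial_\tau m)\tau$ on $\cL_t$. By
\eqref{eq:jets}, both one-sided gradients equal $\dot J$ at $J$. So the jump of
$\varphi_0$ across $\Gamma_t$ is $O(|x-J|^2)$. Remove it as in Step 1, and add
a large multiple of $\eta$. For small $\delta_0$, the resulting function
$\varphi=\varphi_0+O(d^2)$ satisfies (i) and (ii). Extend it to a positive
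piecewise smooth function on $\T^3$.

\emph{Step 3: the velocity.} Choose a smooth field $V_\Gamma$ along $\Gamma_t$
that satisfies (iii) and equals $\dot J$ at the junctions. By
\eqref{eq:angle}, the tangential gradient $\nabla_\Gamma s$ does not vanish at
$J$. After adding a multiple of $\nabla_\Gamma s$, we may therefore assume that
$\partial_ts+V_\Gamma\cdot\nabla s=0$ on $\Gamma_t$ near $J$. This is a
derivative along the moving surface, so it is the same for $s^+$ and $s^-$. The
added multiple vanishes at $J$.

Let $V_1$ be a piecewise smooth field equal to $V_\Gamma$ on $\Gamma_t$ and to
$v$ on $\cL_t$. Set
\[
   V:=V_1-(\partial_ts+V_1\cdot\nabla s)\frac{\nabla s}{|\nabla s|^2}
   \qquad\text{on }\cT,
\]
and cut off the correction just outside $\cT$. For small $\delta_0$ the
correction vanishes on $\Gamma_t$ and on $\cL_t$. Hence $V$ is continuous,
(iii) holds, $V=v$ on $\cL_t$, and $D_ts=0$ on $\cT$, where
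$D_t:=\partial_t+V\cdot\nabla$.

\emph{Step 4: proof of \textup{(iv)}.} Let $\perp$ denote the projection onto
$\omega^\perp$. From the definition of $M$,
\begin{equation}\label{eq:Q}
\begin{aligned}
   M:(I-\omega\otimes\omega)
   &=\frac{|b^\perp|^2}{4\varphi}+\partial_t\varphi
     +\omega\cdot\partial_\omega B\\
   &=\frac{|(\nabla\varphi-\varphi V)^\perp|^2}{4\varphi}+D_t\varphi
     +\varphi\,\omega\cdot\partial_\omega V .
\end{aligned}
\end{equation}
We may assume that $\omega\cdot\n\ge0$, so that
$|\omega-\n|^2\le2(1-(\omega\cdot\n)^2)$. On $\cL_t$ the vector
$\nabla\varphi-\varphi V$ is parallel to $\n=\tau$. Thus the first term on the
last line of \eqref{eq:Q} is $O(d^2+|\omega-\n|^2)$.

Differentiating $D_ts=0$ gives $D_t\nabla s=-(\nabla V)^\top\nabla s$. Hence
$D_t\varphi_0=-\varphi_0\,\n\cdot\partial_{\n}V$. Since $V$ transports the
filament, $D_t$ preserves second-order vanishing on it. Therefore
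\[
   D_t\varphi=-\varphi\,\n\cdot\partial_{\n}V+O(d^2).
\]
On $\cL_t$ and for $a\perp\tau$, the formula for $D_t\nabla s$ gives
$a\cdot D_t\n=-\tau\cdot\partial_aV$. On the other hand,
$a\cdot D_t\tau=a\cdot\partial_\tau V$. As $\n=\tau$ there, $\n$ is an
eigenvector of $\sym\nabla V$ on $\cL_t$. It follows that
\[
   \omega\cdot\partial_\omega V-\n\cdot\partial_{\n}V
   =O\bigl(d\,|\omega-\n|+|\omega-\n|^2\bigr).
\]
Inserting these estimates in \eqref{eq:Q} proves (iv).
\end{proof}

\section{The lower bound by slicing}\label{sec:slicing}

\subsection{Slices, anchors, and regular curves}
Near a junction $J$, choose a smooth function $z$ that is constant along the
normals of $\Gamma_t$, vanishes at $J$, and is such that $(s,z)$ are
coordinates on $\Gamma_t$. This is possible because $\nabla_\Gamma s(J)\ne0$.

We make the level sets of $s$ perpendicular to the interface. For small $h>0$,
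let $f_h$ be smooth, with $f_h=0$ on $[-2h,2h]$, $f_h(r)=r$ for $|r|\ge3h$, and
$0\le f_h'\le C$. In Fermi coordinates $(y,\rho)$ set
\[
   s_h(y,\rho):=s(y,f_h(\rho)).
\]
Then $(s_h,z,\rho)$ is a smooth chart near $J$, bi-Lipschitz uniformly in $h$.
Write $\sigma_J:=s(J)$. By \eqref{eq:angle} and
Proposition~\ref{prop:calibration}(i), there is $\delta_1>0$ such that, for
small $h$,
\begin{equation}\label{eq:margin}
   |\nabla s_h|\le(1-c)\lambda_*\varphi\qquad\text{on }
   \{|s_h-\sigma_J|\le2\delta_1,\ |z|\le2\delta_1,\ |\rho|\le2h\}.
\end{equation}
Choose $c_1\ll\delta_1$ so that the part of $\cL_t$ with
$|s-\sigma_J|\le2c_1$ lies in $\{|z|,|\rho|\le\delta_1/2\}$. We use two kinds
of slices, all contained in $\cT$.

A \emph{large slice} is a rectangle
\[
   \{s_h=\sigma,\ -a_1\le z\le a_2,\ -a_3\le\rho\le a_4\},
   \qquad a_i\in[\delta_1,2\delta_1],\quad|\sigma-\sigma_J|\le2c_1 .
\]
Along the part of the filament where $|s-\sigma_J|\ge c_1$ for all $J$,
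complete $s$ to a smooth chart $(s,z_1,z_2)$. We take it smooth in $t$, with
$z_1=z_2=0$ on $\cL_t$. A \emph{small slice} is a square
\[
   \{s=\sigma,\ |z_1|,|z_2|\le a_0\},\qquad a_0\in[\delta_2,2\delta_2].
\]
Here $\delta_2$ is so small that small slices lie in $\{|\rho|\ge\delta_2\}$,
and lie well inside the large ones when both are defined.

After decreasing $c_1$ and $\delta_2$, there is an interval $I_0$ of values
$\sigma$ whose small slices at $t=0$ lie in the ball $U$ of (H3). The
boundaries of the small slices with
$(\sigma,a_0)\in I_0\times[\delta_2,2\delta_2]$ are called \emph{anchors}.
Proportions of anchors refer to Lebesgue measure in $(\sigma,a_0)$.

Given the $a_i$ and $c_*\in[c_1,2c_1]$, let $D_\sigma$ be the large slice if
$|\sigma-\sigma_J|\le c_*$ for some $J$, and the small slice otherwise. Let
$\mathcal S$ be the boundary of the solid $\bigcup_\sigma D_\sigma$. It
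consists of the curves $\partial D_\sigma$ and of annuli in the level sets
$\sigma=\sigma_J\pm c_*$. There is $\delta_3>0$ such that
$\mathcal S\subset\{d\ge2\delta_3\}$ for all choices. All these constants are
independent of $t$ and of small $h$.

Define
\[
   Y:=R+\widetilde R+\e^{-1/2}|\psi-c_\e\chi|\,\mathbf 1_{\{|\rho|\ge\ell\}}.
\]
By Lemma~\ref{lem:volume}, the last term tends to $0$ in $L^1$. Call a curve
\emph{regular} if $\int Y\,d\cH^1\le\Le^3$ along it. On a regular curve in
$\{\pm\rho\ge h\}$ of length at least $c\ell$, we have $\dist(u,N^\pm)\to0$
uniformly. Indeed, the energy bound keeps $u$ near $N^+\cup N^-$, and the last
term of $Y$ selects the well. By \eqref{eq:slab} below and
Lemma~\ref{lem:osc}, $\Theta(u)$ is also near $N_0$ on a regular normal segment
that joins two such curves across $\Gamma_t$. We call a closed curve essential
if its image under $u$ is essential.

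We cut surfaces into two kinds of \emph{pieces}, with side lengths at least
$\ell$.
\begin{enumerate}[label=(P\arabic*),leftmargin=3em]
\item A \emph{bulk piece} is a piecewise bi-Lipschitz image of a rectangle that
lies in $\{\pm\rho\ge h\}$. If its boundary is regular and essential,
Lemma~\ref{lem:ball} gives $\int e\,d\cH^2\ge c\Le$, where $c$ depends only on
the bi-Lipschitz constant.
\item A \emph{slab piece} is a set $\{(y,\rho):y\in\Gamma',\ |\rho|\le h_*\}$,
where $\Gamma'$ is a short smooth arc in $\Gamma_t$ and $h_*\in[h,2h]$. If its
boundary is regular and essential, then $\int R\,d\cH^2\ge\lambda_*\Le$,
provided that $h$ and then $\e$ are small.
\end{enumerate}
To prove the bound in (P2), put
$e_\nu:=\frac12|\partial_\rho u|^2+\e^{-2}F(u)$. Since
$\e^{-1}|\partial_\rho\psi|\le e_\nu$, considering the two signs of
$\partial_\rho\psi$ gives
\begin{equation}\label{eq:slab}
   0\le e_\nu-\e^{-1}\partial_\rho\psi
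   \le(2-\theta)\bigl(e_\nu-\e^{-1}\theta\,\partial_\rho\psi\bigr).
\end{equation}
Parametrize the piece by arclength on $\Gamma'$ and by $\rho$. By
\eqref{eq:slab}, the resulting map $v$ belongs to $\mathcal A_\e$, and
\[
   \int_Qe_\e(v)-\frac{c_Fl_1}\e\le(1+Ch)\int R\,d\cH^2 .
\]
The bound follows because $\lambda_*<\lambda^\Gamma$.

\subsection{The slicing inequality}
Fix $t$ and a sequence $\e\to0$ along which
\begin{equation}\label{eq:limits}
\begin{gathered}
   \frac R{\Le}\rightharpoonup\mu\quad\text{on }\T^3,\\
   \frac{p\otimes p}{\Le}\rightharpoonup P,\qquad
   \frac{F(u)}{\e^2\Le}\rightharpoonup\mu_F
   \quad\text{on }\T^3\setminus\Gamma_t .
\end{gathered}
\end{equation}
Then $P\ge0$ and $\mu=\frac12\tr P+\mu_F$ on $\T^3\setminus\Gamma_t$. Let
\[
   E:=\Bigl\{x\in\T^3\setminus\Gamma_t:
   \limsup_{r\to0}\frac{\mu(B_r(x))}r>0\Bigr\}.
\]

\begin{proposition}[Slicing inequality]\label{prop:slicing}
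There is $\kappa_0>0$, independent of $t$, with the following property. Suppose
that
\begin{enumerate}[label=\emph{(\alph*)},leftmargin=2.3em]
\item $\mu(\{d\ge\delta_3\})\le\kappa_0$;
\item for each small $\e$, at least half of the anchors are regular and
essential.
\end{enumerate}
Then, for every closed arc $I\subset\R/\mathcal I\mathbb Z$ and with
$\cT_I:=\cT\cap\{s\in I\}$,
\begin{equation}\label{eq:slicing}
   |I|\le\int_{\cT_I\cap E}\frac{|\nabla s|}\lambda
   \Bigl(d\mu-\tfrac12\,\n\cdot dP\,\n\Bigr)
   +(1-c)\int_{\cT_I\cap\Gamma_t}\varphi\,d\mu .
\end{equation}
\end{proposition}

\begin{proof}
Fix small numbers $r\ll h$. We let $\e\to0$, then $r\to0$, then $h\to0$.

\emph{Step 1: almost all slices are essential.} By Fubini's theorem and
Chebyshev's inequality, we can choose the $a_i$, $c_*$, and $h_*\in[h,2h]$,
depending on $\e$, so that the following hold.
\begin{itemize}[leftmargin=2.3em,itemsep=0pt]
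\item $\int_{\mathcal S}Y\,d\cH^2\le C\kappa_0\Le$, with $C$ independent of $h$
and $t$.
\item The integrals of $Y$ over $\{\rho=\pm h_*\}$ are at most $C_h\Le$.
\item The boundaries of the slices at $\sigma_J\pm c_*$, the edges of the large
boxes, and the curves $\mathcal S\cap\{\rho=\pm h_*\}$ are regular.
\item Some anchor of size $a_0$ is regular and essential.
\end{itemize}
By the first property, $\partial D_\sigma$ is regular for all $\sigma$ outside
a set of measure $o(1)$. We also discard those $\sigma$ within $C\ell$ of
$\sigma_J\pm c_*$ or of the level of the anchor.

For each remaining $\sigma$, the part of $\mathcal S$ between the anchor and
$\partial D_\sigma$ can be cut along regular curves into a bounded number of
pieces. The parts in $\{|\rho|\le h_*\}$ are slab pieces, because $s_h$ and $z$
are constant along normals there. The other parts are rectangles, cylinders, or
annuli in one phase. Each cylinder or annulus becomes a bulk piece after a cut
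along a regular arc, which Fubini's theorem provides. The bi-Lipschitz
constants do not depend on $h$ or $t$.

If $\kappa_0$ is small, (P1) and (P2) show that none of these pieces has an
essential boundary. Hence $\Theta(u)$ on $\partial D_\sigma$ is homotopic to
$\Theta(u)$ on the anchor. So $\partial D_\sigma$ is essential.

\emph{Step 2: the vortices occupy few cubes.} Divide the part of
$\bigcup_\sigma D_\sigma$ where $|\rho|\ge h_*$ into coordinate cubes with
sides comparable to $r$, as in \cite{ABO}. By Fubini's theorem, we can place
the walls transversal to the slices so that the integral of $Y$ over all of
them is at most $C_h\Le/r$. Each $D_\sigma$ is then divided into square
\emph{cells} and at most one slab piece. For $\sigma$ outside a set of measure
$o(1)$, all their boundaries are regular. By Step 1, at least one of these
boundaries is essential.

Mark a cube if it contains a cell with regular and essential boundary. In a
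marked cube, choose a section $\{s_h=\text{const}\}$ whose energy is at most
$C/r$ times the energy of the cube. This section, together with the part of the
walls between it and the essential cell, spans the boundary of that cell. The
spanning surface is a bulk piece with a uniform bi-Lipschitz constant, so by
(P1) it has energy at least $c\Le$. Summing over the marked cubes shows that
there are at most $C_h/r$ of them.

Along a subsequence, the union of the marked cubes converges in the Hausdorff
distance to a compact set $K_r\subset\{|\rho|\ge h\}$. This set is covered by
$C_h/r$ balls of radius $Cr$. We claim that
\begin{equation}\label{eq:Kr}
   \mu(K_r\setminus E)\to0\qquad\text{as }r\to0 .
\end{equation}
Let $Z_{\delta,r_0}$ be the set of points $x$ with $\mu(B_a(x))\le\delta a$ for
all $a\le r_0$. The covering gives $\mu(K_r\cap Z_{\delta,r_0})\le C_h\delta$
for small $r$. For each $\delta$, the sets $Z_{\delta,r_0}$ increase as
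$r_0\downarrow0$ and cover $\T^3\setminus(E\cup\Gamma_t)$. This proves
\eqref{eq:Kr}.

\emph{Step 3: integration over the slices.} On a cell, the induced metric
differs from a constant metric by a factor $1+O(C_hr)$. Let
$\n_h:=\nabla s_h/|\nabla s_h|$. Then $e-\frac12|\n_h\cdot p|^2$ is the energy
density of the restriction of $u$ to the slice. By Lemma~\ref{lem:ball}, an
essential cell satisfies
\[
   \int\frac1\lambda\Bigl(e-\tfrac12|\n_h\cdot p|^2\Bigr)d\cH^2
   \ge(1-C_hr-o(1))\Le .
\]
By (P2), an essential slab piece satisfies
$\int\lambda_*^{-1}R\,d\cH^2\ge\Le$. We integrate over $\sigma\in I$, using the
coarea formula and \eqref{eq:margin}, and let $\e\to0$. Since $s_h=s$ for
$|\rho|\ge3h$, the result is
\begin{align*}
   (1-C_hr)|I|\le{}&\int_{\cT_I\cap K_r}\frac{|\nabla s|}\lambda
   \Bigl(d\mu-\tfrac12\,\n\cdot dP\,\n\Bigr)
   +C\mu(\{h\le|\rho|\le3h\})\\
   &+(1-c)\int_{\cT\cap\{s_h\in I,\ |\rho|\le2h\}}\varphi\,d\mu .
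\end{align*}
Let $r\to0$, using \eqref{eq:Kr}, and then $h\to0$.
\end{proof}

Take for $I$ the whole circle and use
Proposition~\ref{prop:calibration}(ii). We obtain the coercivity estimate
\begin{equation}\label{eq:excess}
   \int\varphi\,d\mu-\mathcal I\ge
   c\,\mu\bigl(\T^3\setminus(\cT\cap E)\bigr)
   +c\int_{\cT\cap E}\bigl(d^2\,d\mu+\n\cdot dP\,\n\bigr).
\end{equation}
Note that $\Gamma_t$ is contained in $\T^3\setminus(\cT\cap E)$.

\subsection{The limiting stress tensor}
The following argument is due to Ambrosio and Soner \cite{AS}.

\begin{lemma}\label{lem:stress}
In addition to \eqref{eq:limits}, suppose that
$\Le^{-1}\int_O|\partial_tu|^2$ is bounded for every
$O\Subset\T^3\setminus\Gamma_t$. Then, on $E$, we have $\mu_F=0$ and
$P=(I-\omega\otimes\omega)\mu$ for a measurable unit vector field $\omega$.
\end{lemma}

\begin{proof}
Write $\mu I-P=\mathsf A\mu$. By \eqref{eq:stress}, $\dv(\mathsf A\mu)$ is a
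Radon measure on $\T^3\setminus\Gamma_t$. Let $x$ be a $\mu$-Lebesgue point of
$\mathsf A$ at which $|\dv(\mathsf A\mu)|(B_r(x))/\mu(B_r(x))$ stays bounded as
$r\to0$. Almost every point has these properties.

Rescale $\mu\mres B_r(x)$ to a probability measure on $B_1$. Any weak limit
$\nu$ as $r\to0$ satisfies $\mathsf A(x)\nabla\nu=0$ in $B_1$. Suppose that
$\mathsf A(x)$ has rank at least $2$. Then $\nu$ is invariant in two
directions, so $\nu(\overline{B_a})\le Ca^2$ for $a\le\frac14$. For a small
fixed $a$, it follows that $\mu(B_{ar}(x))\le\frac a2\mu(B_r(x))$ for all small
$r$. Thus $\mu(B_r(x))=o(r)$, and $x\notin E$.

So almost everywhere on $E$, the matrix $dP/d\mu\ge0$ has the eigenvalue $1$ at
least twice. Its trace equals $2-2\,d\mu_F/d\mu$, which proves the lemma.
\end{proof}

\section{Proofs of the main results}\label{sec:proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
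By Section~\ref{sec:relative}, it remains to prove that
$R/\Le\rightharpoonup\fm_t$. Let $(s,\varphi,V)$ be the calibration, and let
$w_\ell$ be as in Proposition~\ref{prop:weighted}. Consider the statement
\begin{equation}\label{eq:induction}
   \frac{R(\cdot,t)}{\Le}\rightharpoonup\fm_t\ \text{ for all }t\le t_0,
   \qquad\int_0^{t_0}\!\!\int|w_\ell|^2=o(\Le).
\end{equation}
It holds for $t_0=0$. We show that it passes from $t_0$ to
$t_1:=\min\{t_0+\tau_0,T\}$, where $\tau_0>0$ does not depend on $t_0$.

\emph{Step 1: conditions \textup{(a)} and \textup{(b)} hold for $t\le t_1$.}
Apply \eqref{eq:crude} on $[t_0,t]$ with the weight $\beta+d^2$, where
$\beta>0$. By \eqref{eq:apriori} and \eqref{eq:induction},
\[
   \limsup_{\e\to0}\frac1{\Le}\Bigl(\int d^2R(\cdot,t)
   +\int_{t_0}^t\!\int d^2|w|^2\Bigr)\le C\beta+C_\beta\tau_0=:\kappa_1 .
\]
We can make $\kappa_1$ as small as we wish by choosing first $\beta$ and then
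$\tau_0$. This gives (a).

Let $O_t$ be the region swept out by the anchors at time $t$. It stays away
from $\Gamma_t\cup\cL_t$. We have $|\partial_tu|^2\le2|w|^2+C_\beta e$. Using
also \eqref{eq:induction} on $[0,t_0]$, and increasing $C_\beta$ in the
definition of $\kappa_1$, we obtain for $0<t\le t_1$
\begin{equation}\label{eq:cylinder}
   \limsup_{\e\to0}\frac1{\Le}\int_0^t\!\int_{O_{t'}}
   \Bigl(|\partial_tu|^2+\frac et\Bigr)\,dx\,dt'\le C\kappa_1 .
\end{equation}

Each anchor sweeps out a cylinder in space-time over $[0,t]$. Rescale it to
unit height. By \eqref{eq:cylinder}, the energy of $u$ on this cylinder is at
most $C\kappa_1\Le$ for at least two thirds of the anchors. All but a
proportion $o(1)$ of the anchors are regular at times $0$ and $t$. By (H3), all
are essential at time $0$.

Take an anchor with these properties, and cut its cylinder along a generator of
energy $O(\Le)$. Along this generator $u$ stays near the same well. If
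$\kappa_1$ is small, Lemma~\ref{lem:ball} shows that the boundary of the
resulting rectangle is not essential. So the anchor is essential at time $t$.
This proves (b).

\emph{Step 2: Gronwall's inequality.} Define
\[
   \mathfrak e_\e(t):=\frac1{\Le}\int\varphi R-\mathcal I,\qquad
   \mathfrak d_\e(t):=\frac1{\Le}\int\varphi|w_\ell|^2 .
\]
Let $\mathfrak h_\e(t)$ be the right side of \eqref{eq:weighted} divided by
$\Le$. Then $\mathfrak e_\e'+\mathfrak d_\e\le\mathfrak h_\e$, and both
$\mathfrak e_\e$ and $\mathfrak h_\e$ are uniformly bounded. We claim that
there is a constant $C_1$ such that
\begin{equation}\label{eq:claim}
   \mathfrak r_\e(t):=\bigl(\mathfrak h_\e-\tfrac12\mathfrak d_\e
   -C_1\mathfrak e_\e\bigr)_+(t)\to0
   \qquad\text{for each }t\in(0,t_1].
\end{equation}

It suffices to consider sequences along which $\mathfrak d_\e(t)$ is bounded
and \eqref{eq:limits} holds. Along such a sequence,
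\[
   \limsup\mathfrak h_\e(t)\le C\mu(\Gamma_t)
   +\int_{\T^3\setminus\Gamma_t}\bigl(M:dP+C\,d\mu_F\bigr).
\]
Outside $\cT\cap E$, the right side contributes at most $C\mu$. On
$\cT\cap E$, Lemma~\ref{lem:stress} gives $\mu_F=0$ and
$\n\cdot P\n=(1-(\omega\cdot\n)^2)\mu$. So
Proposition~\ref{prop:calibration}(iv) gives
\[
   M:P\le C\bigl(d^2\mu+\n\cdot P\n\bigr)\qquad\text{on }\cT\cap E .
\]
By Step 1, \eqref{eq:excess} applies. Hence
$\limsup\mathfrak h_\e(t)\le C_1\lim\mathfrak e_\e(t)$, which proves
\eqref{eq:claim}.

Now $\mathfrak e_\e'+\frac12\mathfrak d_\e\le C_1\mathfrak e_\e+\mathfrak r_\e$,
and $\mathfrak e_\e(0)\to0$ by (H2). By \eqref{eq:claim} and dominated
convergence, for $t\le t_1$,
\[
   e^{-C_1t}\mathfrak e_\e(t)
   +\frac12\int_0^te^{-C_1t'}\mathfrak d_\e\,dt'
   \le\mathfrak e_\e(0)+\int_0^t\mathfrak r_\e\,dt'\to0 .
\]
Since $\liminf\mathfrak e_\e(t)\ge0$ by \eqref{eq:excess}, both terms on the
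left tend to zero.

\emph{Step 3: identification of the limit.} Let $\mu$ be a subsequential limit
of $R/\Le$ at a time $t\le t_1$. Then $\int\varphi\,d\mu=\mathcal I$. By
\eqref{eq:excess}, $\mu$ is concentrated on $\cL_t\setminus\Gamma_t$. By
\eqref{eq:slicing}, the image of $\varphi\mu$ under $s$ dominates Lebesgue
measure on $\R/\mathcal I\mathbb Z$. The two measures have the same mass, so
they are equal. Since $ds=\lambda\varphi\,d\cH^1$ on $\cL_t$, we conclude that
$\mu=\fm_t$.

Thus \eqref{eq:induction} holds with $t_1$ in place of $t_0$. We reach $T$ in
finitely many steps.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:data}]
Round off the corners of $\cL_0$ within distance $\delta$ of the junctions.
This gives smooth curves $\cL^\delta$, transversal to $\Gamma_0$, whose
weighted length measures converge to $\fm_0$ as $\delta\to0$. Since
$\cL^\delta$ is null-homologous, it is the regular zero set of a smooth map
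$f:\T^3\to\mathbb C$. By polar decomposition, we may arrange that $df$ is an
isometry on each normal plane of $\cL^\delta$.

Let $\bar\rho$ be a smooth truncation of $\rho(\cdot,0)$ that agrees with it on
the support of $\xi$. Put $\vartheta:=f/|f|$ and
\[
   u^{\e,\delta}:=\min\{1,|f|/\e\}\,\gamma(\vartheta,\bar\rho/\e).
\]
The set $\{|f|<\e\}$ has volume $O(\e^2)$, and $R_\e=O(\e^{-2})$ on it. Along a
minimal connection,
$\frac12|\partial_y\gamma|^2=F(\gamma)=\frac12\partial_y\Psi(\gamma)$. Hence,
on $\{|f|>\e\}$,
\[
   R_\e=\tfrac12|\partial_\vartheta\gamma|^2|\nabla\vartheta|^2
   +O\bigl((\e^{-2}\bar\rho^2+\e^{-1}|\nabla\vartheta|)\,
   e^{-c|\bar\rho|/\e}\bigr).
\]
The error has a bounded integral, because
$|\nabla\vartheta|\le C/\dist(\cdot,\cL^\delta)$ and $\cL^\delta$ is
transversal to $\Gamma_0$. At the two ends of $\gamma$ we have
$\pi|\partial_\vartheta\gamma|^2=\lambda^\pm$. So the main term, divided by
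$\Le$, converges to $\lambda\cH^1\mres\cL^\delta$.

Let $\delta=\delta(\e)\to0$ slowly, and mollify at a sufficiently small scale.
Then (H1) and (H2) hold, and (H3) holds in any small ball centered on $\cL_0$
away from the junctions.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:homothetic}]
The map $\Pi:=a^-\Theta$ is the nearest-point projection onto the ball of
radius $a^-$, and it sends $\mathcal K$ onto $N^-$. Let $v\in\mathcal A_\e$.
Where $|v|\le a^-$, we have $\Pi(v)=v$ and $\nabla\Psi(v)=0$. Where $|v|>a^-$,
the radial derivatives satisfy
\[
   \tfrac12\bigl|\nabla|v|\bigr|^2+\e^{-2}f_0(|v|)
   \ge\e^{-1}\partial_2\Psi(v),
\]
and the angular derivatives of $v$ dominate those of $\Pi(v)$. By
\eqref{eq:homothetic}, in both cases
\[
   e_\e(v)-\e^{-1}\partial_2\Psi(v)\ge\tfrac12|\nabla\Pi(v)|^2
   +c\,\e^{-2}\dist^2(\Pi(v),N^-).
\]
The one-dimensional version of this inequality bounds the energy of $\Pi(v)$ on
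the vertical sides of $Q$ by $C\Le^4$. Condition (i) gives the same bound on
the horizontal sides. Lemma~\ref{lem:ball}, applied to $\Pi(v)$, and
\eqref{eq:cell} now yield $\lambda^\Gamma\ge\lambda^-$.

Since $\sin\alpha^-<1$, the upper bound in \eqref{eq:angle} always holds. Also
$\lambda^+/\lambda^-=(a^+/a^-)^2$, which gives the stated form of Snell's law.
Finally, Proposition~\ref{prop:data} applies with
$\gamma(\vartheta,y)=r(y)\,\varpi(\vartheta)$. Here $r'=\sqrt{2f_0(r)}$ with
$r(\pm\infty)=a^\pm$, and $\varpi$ is a shortest noncontractible closed
geodesic in $N_0$.
\end{proof}

\end{document}
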